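\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{con}{Conventions}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbf{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\tw}[1]{\langle #1\rangle}
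\DeclareMathOperator{\rank}{rank}

\title[A numerical criterion for ample cotangent bundles]{A numerical criterion for ampleness of cotangent bundles of general complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a smooth projective variety. We compute the limit, as the degrees go to infinity, of the nef threshold of the cotangent bundle of a general complete intersection of codimension $c$ in $M$. It equals the limiting threshold of $\Omega_M$ along complete intersections of codimension $2c$, and it is given by intersection numbers on $\P(TM)$. For $2c\geq\dim M$, this is the theorem of Brotbek--Darondeau and Xie. We give applications in the range $2c<\dim M$. First, in every variety of general type of dimension $2n-1$, general $n$-dimensional complete intersections of large degrees have ample cotangent bundle. Next, up to finitely many multi-degrees, a general complete intersection surface in $\P^N$ has ample cotangent bundle exactly when $c_1^2>c_2$. We also settle a question of Etesse on intermediate ampleness. Finally, in $\P^N$, we show that the nef and pseudoeffective thresholds both tend to $2-\frac{2c}{N}$, and that, away from two critical slopes, large twisted symmetric powers of the cotangent bundle have a single non-zero cohomology group.
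\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction.}

This paper determines how positive the cotangent bundle of a general complete intersection of large multi-degree is, in any codimension and inside any smooth projective variety. The answer is a numerical criterion on the ambient variety.

We begin with what is known. Let $X$ be a smooth complete intersection of codimension $c$ in a smooth projective variety $M$ of dimension $N$. If $M=\P^N$ and $2c<N$, then $X$ carries no symmetric differential, by Br\"uckmann--Rackwitz \cite{BR} and Schneider \cite{Sch}. For $2c\geq N$, Debarre \cite{Deb} proved that $\Omega_X$ is ample when $M$ is an abelian variety and $X$ is general of large multi-degree, and he conjectured the same for $\P^N$. Brotbek treated surfaces \cite{Bro14} and large codimensions \cite{Bro16}. The conjecture was then proved by Brotbek--Darondeau \cite{BD} and by Xie \cite{Xie}, and it holds in every $M$. Effective degree bounds can be found in \cite{Xie,Deng,CR}.

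These ampleness theorems all assume $2c\geq N$, where the geometry of $M$ has no influence on the answer. Much less is known when $2c<N$, even for surfaces in $\P^3$. For complete intersections of small codimension in $\P^N$, the bundle $\Omega_X(2)$ is globally generated, while $S^m\Omega_X(l)$ has no section for $l<m$. The slopes at which sections and then ampleness appear therefore lie between $1$ and $2$. Gounelas--Ottem \cite{GO} located the first of them for very general quartic surfaces. Etesse \cite{Ete}, prompted by a question of H\"oring on such slopes, constructed explicit complexes computing the cohomology of negatively twisted symmetric powers of $\Omega_X$. He also asked whether cutting by a general hypersurface of large degree always improves the intermediate ampleness of the cotangent bundle by two units. For hypersurfaces of $\P^N$ this is true by H\"oring--Liu--Shao \cite{HLS}.

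We now describe the content of the paper.
\medskip

In Section \ref{sect: thresholds}, we introduce the invariants which govern the problem. Fix a very ample line bundle $A$ on $M$. For a vector bundle $E$ on $M$, let $\xi$ be the tautological class on $\P(E^\vee)$. We say that $E\tw{t}$ is ample, nef or pseudoeffective if $\xi+tA$ is so. For $r\geq0$, set
\[
t_r(E)\coloneqq\inf\big\{t\in\R \ \big|\ (\xi+tA)^{\dim V-r}\cdot A^r\cdot V\geq0\ \text{ for all } V\big\},
\]
where $V$ runs over the subvarieties of $\P(E^\vee)$ of dimension at least $r$. Thus $t_0(E)$ is the nef threshold of $E$, and $t_r(E)=-\infty$ for $r\geq N$.

In Section \ref{sect: proof}, we prove our main result (see Theorem \ref{thm: cotangent}).

\begin{introthm}\label{thm: A}
Let $1\leq c<N$, and let $t\neq t_{2c}(\Omega_M)$ be a real number. There exists $d_0$ such that the following holds for complete intersections $X=H_1\cap\dots\cap H_c$ with $H_j\in|d_jA|$ and $d_1,\dots,d_c\geq d_0$.
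\begin{enumerate}[(i)]
\item If $t>t_{2c}(\Omega_M)$, then $\Omega_X\tw{t}$ is ample for general $X$.
\item If $t<t_{2c}(\Omega_M)$, then $\Omega_X\tw{t}$ is not nef for any smooth $X$.
\end{enumerate}
\end{introthm}

The same proof shows that $t_r(E)$ is the limit of the nef thresholds of $E$ on general complete intersections of codimension $r$ (Corollary \ref{cor: restriction}). So passing from $\Omega_M$ to $\Omega_H$, for a general hypersurface $H$ of large degree, has the same effect on positivity as restricting $\Omega_M$ to the intersection of \emph{two} such hypersurfaces. For $2c\geq N$, Theorem \ref{thm: A} gives a new proof of Debarre's conjecture.

Part (ii) is a computation of intersection numbers. Here is the idea for part (i). If it fails, the class at the nef threshold of $\P(TX)$ has degree zero on some subvariety $W$. As $X$ varies, $W$ sweeps out a subvariety $V\subset\P(TM)$. The numerical hypothesis produces many sections on $V\cap\P(TX)$, with a margin independent of $V$, and we need one which does not vanish on $W$. We use two families for this. Over a linear family of bounded dimension, there are sections of weight $m$ whose degree in the parameters is only $O(m/d)$, where $d=\min d_j$. This bounds their multiplicity along $W$. Over the family of all complete intersections, each derivative with respect to the parameters costs a bounded twist. Removing the vanishing along $W$ thus costs $O(m/d)$, which is less than the margin.

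Differentiation along the universal family goes back to Clemens, Ein and Voisin \cite{Cle,Ein,Voi}. It was applied to base loci by Siu \cite{Siu} and Diverio--Merker--Rousseau \cite{DMR}, and combined with Morse inequalities for cotangent bundles in \cite{Bro14,CR}. In these works, the number of derivatives is of the order of $m$. The new points here are the bound $O(m/d)$, obtained by a count in the style of Siegel's lemma, and its uniformity in $V$. Different arguments by variation of parameters appear in \cite{EKL,GHX}. Inequalities like those defining $t_r$ occur in numerical criteria for Hessian equations \cite{FLZZ}, which we do not use.
\medskip

Section \ref{sect: applications} is devoted to applications. In Section \ref{subs: general type}, we treat the case $2c=N-1$, where the criterion involves only the minimal Harder--Narasimhan slope $\mu_{\min}(\Omega_M)$ with respect to $A$ (see Theorem \ref{thm: odd}).

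\begin{introthm}
Let $n\geq2$, and suppose that $\dim M=2n-1$. If $M$ is of general type, or more generally if $\mu_{\min}(\Omega_M)>0$, then a general $n$-dimensional complete intersection of large multi-degree in $M$ has ample cotangent bundle. For threefolds, the condition $\mu_{\min}(\Omega_M)>0$ is also necessary.
\end{introthm}

The dimension is optimal. Indeed, by \cite{Sch}, neither $\P^{2n-1}$ nor its hypersurfaces of general type contain an $n$-fold with ample cotangent bundle.

In Section \ref{subs: degrees}, we deduce sharp conditions on the degrees in Debarre's conjecture (see Corollaries \ref{cor: first degree} and \ref{cor: surfaces}).

\begin{introthm}
Fix $N\geq4$. For all but finitely many multi-degrees, a general complete intersection surface in $\P^N$ has ample cotangent bundle if and only if $c_1^2>c_2$. In $\P^4$, for all but finitely many bi-degrees $d_1\leq d_2$, this happens exactly when $d_1\geq6$.
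\end{introthm}

In $\P^4$, ampleness was known for $d_1,d_2\geq34$ \cite{Bro14}.

In Section \ref{subs: intermediate}, we turn to Etesse's question. Its literal form has a negative answer. It has a positive answer once $q$-ampleness is replaced by ampleness on a complete intersection of codimension $q$, which is a stronger property. In particular, for $2c\leq N$, a general complete intersection of large multi-degree in any $M$ has $(N-2c)$-ample cotangent bundle.

Finally, in Section \ref{subs: projective}, we compute $t_r(\Omega_{\P^N})$ and return to the cohomology groups studied in \cite{Ete} (see Theorems \ref{thm: slopes} and \ref{thm: natural}).

\begin{introthm}
Let $1\leq c<\frac N2$, and let $X\subset\P^N$ be a general complete intersection of codimension $c$. As the degrees go to infinity, the nef and the pseudoeffective thresholds of $\Omega_X$ both tend to $t_*\coloneqq2-\frac{2c}{N}$.

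Moreover, let $I$ be a compact interval containing neither $1$ nor $t_*$, and suppose that the degrees are large in terms of $I$. For $m\gg0$ and $l/m\in I$, the bundle $S^m\Omega_X(l)$ has exactly one non-zero cohomology group. It lies in degree $0$ if $l/m>t_*$, in degree $1$ if $1<l/m<t_*$, and in degree $N-2c$ if $l/m<1$.
\end{introthm}

For surfaces in $\P^3$, the limiting slope is thus $\frac43$.

All these results concern general members of large degree. We do not optimize $d_0$, and we do not produce the explicit equations in $\P^4$ sought in \cite[Section 4.5]{Ete}. The boundary case $t=t_{2c}(\Omega_M)$ is decided only in the situations of Sections \ref{subs: general type} and \ref{subs: degrees}.

\begin{con}
We work over $\C$. Varieties are integral, and subvarieties are closed. ``General'' means outside a proper Zariski closed subset. As in \cite{Ete}, $\P(\cdot)$ denotes the space of lines, so that $\O(m)$ on $\P(E^\vee)$ has direct image $S^mE$. Line bundles are written additively, and pull-backs are omitted. Hypersurfaces of $M$ are members of the systems $|dA|$, and $d$ is called the degree. We use freely that ampleness is open in proper families \cite[Theorem 1.2.17]{Laz}.
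\end{con}

\section{Numerical thresholds and systems of conditions.}\label{sect: thresholds}

In this section and the next one, $\pi\colon Y\to M$ is a morphism of projective varieties, $A$ is very ample on $M$, and $L$ is a $\pi$-ample line bundle on $Y$. We set $\nu\coloneqq\dim Y$, and we fix an integer $a$ such that
\[
\Theta\coloneqq L+aA\qquad\text{and}\qquad\Theta-A
\]
are ample. The main example is $Y=\P(TM)$, with $L=\xi$.

\subsection{Numerical thresholds.}

\begin{definition}
An $\R$-divisor class $D$ on $Y$ is \emph{$(A,r)$-nef} if $D^{\dim V-r}\cdot A^r\cdot V\geq0$ for every subvariety $V\subset Y$ of dimension at least $r$. We denote by $t_r(L)$ the infimum of the numbers $t$ such that $L+tA$ is $(A,r)$-nef.
\end{definition}

\begin{lemma}\label{lemma: basic}
Let $D$ be $(A,r)$-nef and let $D'$ be nef. For every subvariety $V$ of dimension $p\geq r$, one has
\[
(D+D')^{p-r}\cdot A^r\cdot V\geq (D')^{p-r}\cdot A^r\cdot V\geq0.
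\]
In particular, $L+tA$ is $(A,r)$-nef for all real $t\geq t_r(L)$. Moreover $t_r(L)\leq a-1$, and $t_r(L)=-\infty$ if $r\geq\dim M$.
\end{lemma}

\begin{proof}
By continuity, one may assume that $D'$ is ample and rational. Each $(D')^l\cdot V$ is then represented by an effective $\Q$-cycle, so every term in the binomial expansion is non-negative. The bound $t_r(L)\leq a-1$ holds because $\Theta-A$ is ample. If $r\geq\dim M$, then $A^r\cdot V$ is represented by an effective cycle, possibly zero, supported in fibres of $\pi$. On these fibres, $L+tA$ is ample for every $t$.
\end{proof}

\subsection{Systems of conditions.}

Fix an integer $\kappa\geq1$ such that $\kappa\Theta$ is globally generated.

\begin{definition}
A \emph{system of $r$ conditions of degree at least $d$} is an exact sequence of vector bundles
\[
0\longrightarrow K\longrightarrow R\otimes\O_Y\longrightarrow J\longrightarrow0,
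\]
where $R$ is a finite-dimensional vector space and $\rank J=r\geq1$, such that:
\begin{enumerate}[({C}1)]
\item $J$ is an iterated extension of line bundles $\lambda_j=d_jA+\eta_jL$, for $1\leq j\leq r$, with $d_j\geq d$ and $\eta_j\in\{0,1\}$;
\item $K\otimes\O_Y(\kappa\Theta)$ is globally generated.
\end{enumerate}
For $\sigma\in\P(R)$, we denote by $Y_\sigma\subset Y$ the zero scheme of the corresponding section of $J$.
\end{definition}

A direct sum of systems is again a system. What matters in the following two examples is that $\kappa$ can be chosen independently of $d$.

\begin{example}\label{ex: systems}
Embed $M$ in a projective space by $|A|$. Let $R_d\coloneqq S^dH^0(M,A)$ be the space of forms of degree $d\geq2$. It maps onto $H^0(M,dA)$ for $d\gg0$.
\begin{enumerate}[(a)]
\item Evaluation of forms gives a surjection from $R_d\otimes\O_Y$ onto $J_d\coloneqq dA$. The zero schemes are the preimages of the hypersurfaces of $M$.
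\item Let $M$ be smooth, $Y=\P(TM)$ and $L=\xi$. Pull back to $Y$ the sequence of first order jets of $dA$, and push it out along the quotient $\pi^*\Omega_M\to\O(\xi)$. This gives an extension
\[
0\longrightarrow dA+\xi\longrightarrow J_d\longrightarrow dA\longrightarrow0.
\]
For $M=\P^N$, this is the bundle of \cite[Section 2.3]{Ete}. Since $A$ is very ample, $R_d$ generates $J_d$. The zero scheme of a form $P$ is given at $(x,[v])$ by $P(x)=\mathrm{d}P_x(v)=0$.
\end{enumerate}
In both cases, a fibre of the kernel $K_d$ is the degree $d$ part of the ideal of a subscheme of length at most $2$ of the projective space. Such an ideal is generated in degrees at most $2$. Hence $K_d$ is a quotient of $K_2\otimes R_{d-2}$, and (C2) holds for all $d$ as soon as it holds for $d=2$.
\end{example}

\subsection{The general statement.}

\begin{theorem}\label{thm: main}
Fix $Y,A,L,r,\kappa$ and a real number $t\neq t_r(L)$. There exists $d_0$ such that, for every system of $r$ conditions of degree at least $d_0$:
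\begin{enumerate}[(i)]
\item if $t>t_r(L)$, then $L+tA$ is ample on $Y_\sigma$ for general $\sigma$;
\item if $t<t_r(L)$, then $L+tA$ is not nef on any $Y_\sigma$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of (ii)]
Choose a rational $t'$ with $t<t'<t_r(L)$, and a subvariety $V$ of dimension $p\geq r$ with $(L+t'A)^{p-r}\cdot A^r\cdot V<0$. By (C1),
\[
c_r(J)=d_1\cdots d_r\prod_j\Big(A+\frac{\eta_j}{d_j}L\Big),
\]
so $(L+t'A)^{p-r}\cdot c_r(J)\cdot V<0$ when the $d_j$ are large. As $R$ generates $J$, the scheme $V\cap Y_\sigma$ represents $c_r(J)\cdot V$ for general $\sigma$. Thus $L+t'A$ is not ample on the general $Y_\sigma$.

Suppose that $L+tA$ is nef on some $Y_\sigma$. Since $t<t'<a$, the class $L+t'A$ is a strict convex combination of $L+tA$ and $\Theta$. It is therefore ample on this $Y_\sigma$, and so on the general one. This is a contradiction.
\end{proof}

\section{Ampleness on the general zero locus.}\label{sect: proof}

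This section proves Theorem \ref{thm: main}(i). We may assume that the general $Y_\sigma$ is non-empty.

\subsection{Some notations.}

Consider a system of $r$ conditions of degree at least $d$, with $d'\coloneqq\min(d,d-a)>0$. By (C1), one can write
\begin{equation}\label{eq: roots}
\lambda_j=d'_jA+\eta_j\Theta,\qquad d'_j\geq d'.
\end{equation}
Set $\tau\coloneqq r+\nu$. Adding to $R$ a summand which maps to zero in $J$ changes neither the hypotheses nor the conclusion, so we assume $\dim R>\tau$. Let $B\coloneqq\P(R)$, and let $\mathbf k$ be an algebraic closure of $\C(B)$. As a field, $\mathbf k$ is isomorphic to $\C$.

For a subvariety $V\subset Y$, let
\[
\cV\coloneqq\P(K_{|V})\subset B\times V
\]
be the family of the schemes $V\cap Y_\sigma$. It is a variety of dimension $\dim B+\dim V-r$. Let $\overline V\coloneqq\cV\times_B\operatorname{Spec}\mathbf k$ be its geometric generic fibre. If $\overline V$ is non-empty, it is reduced of pure dimension $e\coloneqq\dim V-r$, and its components are conjugate over $\C(B)$. Intersection numbers on it of classes coming from $Y$ are computed by the cycle $c_r(J)\cdot V$. We set $\deg\overline V\coloneqq\Theta^e\cdot\overline V>0$.

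Let $T=\P(U)\subset B$ be a general linear subspace of dimension $\tau$. Since $\dim U>r+\nu$, the map $U\otimes\O_Y\to J$ is surjective. Call $K_U$ its kernel. Then
\[
\cV_T\coloneqq\cV\times_BT=\P\big((K_U)_{|V}\big)
\]
is a projective bundle over $V$, of dimension $e+\tau$. With $F\coloneqq\O_T(1)$, its class in $T\times V$ is
\begin{equation}\label{eq: class}
[\cV_T]=c_r(J\otimes F)=\sum_{i=0}^rc_{r-i}(J)\,F^i.
\end{equation}

\subsection{An estimate which is uniform in the subvariety.}

\begin{lemma}\label{lemma: uniform}
Let $0<u_1<u_2$ be such that $\Theta-u_2A$ is $(A,r)$-nef, and set $\varepsilon\coloneqq\frac14(1-u_1/u_2)^\nu$. Suppose that $d'\geq r^2(1+u_1)^\nu/\varepsilon$. Then, for every subvariety $V$ of dimension $e+r$ with $e\geq0$, and every $u\in[0,u_1]$,
\[
(\Theta-uA)^e\cdot c_r(J)\cdot V\geq2\varepsilon\;\Theta^e\cdot c_r(J)\cdot V.
\]
\end{lemma}

\begin{proof}
Set $\theta_i\coloneqq\Theta^{e+r-i}\cdot A^i\cdot V$. These numbers are non-negative, and they are non-increasing in $i$ because $\Theta-A$ is nef. By \eqref{eq: roots}, one has $c_r(J)=\sum_{i=0}^rw_iA^i\Theta^{r-i}$, where $w_i$ is the product of $d_1'\cdots d_r'$ with the elementary symmetric function of degree $r-i$ in the numbers $\eta_j/d'_j$. Therefore
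\[
0\leq w_i\leq\frac r{d'}\,w_{i+1}\qquad(0\leq i<r).
\]
Let $x\coloneqq\Theta^e\cdot c_r(J)\cdot V=\sum_{i=0}^r w_i\theta_i$. For $i<r$ and $j>i$, put $j'=\min(j,r)$. Since $r\leq d'$, one gets
\[
w_i\theta_j\leq\frac r{d'}\,w_{j'}\theta_{j'}\leq\frac r{d'}\,x.
\]
Expanding $(\Theta-uA)^e$ then gives, for $i<r$,
\[
w_i\,(\Theta-uA)^e\cdot A^i\cdot\Theta^{r-i}\cdot V\geq w_i\theta_i-(1+u_1)^\nu\,\frac r{d'}\,x.
\]
For $i=r$, write
\[
\Theta-uA=\frac u{u_2}(\Theta-u_2A)+\Big(1-\frac u{u_2}\Big)\Theta.
\]
Lemma \ref{lemma: basic} yields $(\Theta-uA)^e\cdot A^r\cdot V\geq4\varepsilon\theta_r$. Summing over $i$ and using $4\varepsilon\leq1$, one obtains the lower bound $4\varepsilon x-r^2(1+u_1)^\nu x/d'$, which is at least $2\varepsilon x$.
\end{proof}

\subsection{Sections of small degree in the parameters.}

The next lemma says that a class with large volume on $\overline V$ has sections over $T$ whose degree in the parameters is small. Its constant does not depend on $V$.

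\begin{lemma}\label{lemma: Siegel}
Let $V\subset Y$ be a subvariety with $\overline V$ non-empty of dimension $e\geq1$. Let $0<\varepsilon\leq1$, and let $v,b$ be positive rational numbers. Suppose that, for $m$ large and divisible,
\begin{equation}\label{eq: volume}
h^0\big(\overline V,m(\Theta-vA)\big)\geq\varepsilon\,\deg\overline V\;\frac{m^e}{e!}-o(m^e),
\end{equation}
and that
\[
b>\frac{v\,r\,\tau}{\varepsilon\,d'}.
\]
Then, for general $T$, there exists $m\geq1$ with $H^0\big(\cV_T,\,m(\Theta-vA)+mbF\big)\neq0$.
\end{lemma}

\begin{proof}
We only require of $T$ that $U$ generates $J$, and that $T$ meets the open set over which $\cV\to B$ is flat. Let $f\colon\cV_T\to T$ be the projection.

\smallskip\noindent\emph{Step 1: an inequality between intersection numbers.} For $0\leq i\leq r$, set
\[
x_i\coloneqq\Theta^{e+i}\cdot c_{r-i}(J)\cdot V,\qquad y_i\coloneqq\Theta^{e+i-1}\cdot A\cdot c_{r-i}(J)\cdot V.
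\]
These numbers are non-negative, and $x_0=\deg\overline V$. For $0\leq k<r$, one has
\[
(k+1)\,c_{k+1}(J)=\sum_{|I|=k}\ \prod_{i\in I}\lambda_i\ \sum_{j\notin I}\lambda_j.
\]
Each inner sum is non-empty, and each $\lambda_j-d'A$ is nef. So $(k+1)c_{k+1}(J)-d'A\,c_k(J)$ is a sum of products of nef classes. Taking $k=r-i$ gives
\begin{equation}\label{eq: xy}
y_i\leq\frac r{d'}\,x_{i-1}\qquad(1\leq i\leq r).
\end{equation}

\smallskip\noindent\emph{Step 2: counting sections.} Choose a section of $A$ which is non-zero on $\cV_T$, and let $\cD\subset\cV_T$ be its divisor, possibly empty. Choose a second section of $A$ which vanishes at no associated point of $\cD$. Let $m$ be large and divisible, and put $k\coloneqq mb$. Consider the sheaves
\[
\cE_j\coloneqq f_*\O_{\cV_T}(m\Theta-jA)\quad(0\leq j\leq mv),\qquad\cG\coloneqq f_*\O_\cD(m\Theta).
\]
The first section gives inclusions $\cE_{j+1}\subset\cE_j$, and $\cE_j/\cE_{j+1}$ embeds in $f_*\O_\cD(m\Theta-jA)$. The $j$th power of the second section embeds the latter sheaf in $\cG$.

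Let $n_k\coloneqq h^0(T,\O(k))=\binom{k+\tau}{\tau}$. For a coherent sheaf $\cQ$ on $T$, define
\[
\Delta(\cQ)\coloneqq h^0(T,\cQ(k))-n_k\rank\cQ.
\]
We claim that $\Delta(\cQ)\leq\Delta(\cG)$ for every subsheaf $\cQ\subset\cG$. By Serre vanishing on $Y\times\operatorname{Spec}\C(T)$, the sections of $m\Theta$ on $Y$ generate $\cG$ at the generic point of $T$. One can thus choose $\rho=\rank\cG-\rank\cQ$ global sections of $\cG$ which are generically independent modulo $\cQ$. They give an injection $\O_T^{\oplus\rho}\oplus\cQ\to\cG$, and the claim follows.

Consequently $\Delta(\cE_j)\leq\Delta(\cE_{j+1})+\Delta(\cG)$ for each $j<mv$. Summing these inequalities gives
\begin{equation}\label{eq: count}
h^0\big(T,\cE_{mv}(k)\big)\geq n_k\rank\cE_{mv}+\Delta(\cE_0)-mv\,\Delta(\cG).
\end{equation}
The left-hand side is the dimension of the space in the statement.

\smallskip\noindent\emph{Step 3: asymptotics.} Put $\alpha_i\coloneqq\dfrac{b^{\tau-i}}{(\tau-i)!\,(e+i)!}$. The class $\Theta+bF$ is ample on $T\times Y$. By \eqref{eq: class} and asymptotic Riemann--Roch on $\cV_T$ and on $\cD$,
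\begin{align*}
h^0(T,\cE_0(k))&=m^{e+\tau}\sum_{i=0}^r\alpha_ix_i+o(m^{e+\tau}),\\
h^0(T,\cG(k))&=m^{e+\tau-1}\sum_{i=0}^r\frac{b^{\tau-i}\,y_i}{(\tau-i)!\,(e+i-1)!}+o(m^{e+\tau-1}).
\end{align*}
By Riemann--Roch on the generic fibre of $f$, the terms with $i=0$ are the leading terms of $n_k\rank\cE_0$ and of $n_k\rank\cG$. Hence
\begin{align*}
\Delta(\cE_0)&=m^{e+\tau}\sum_{i=1}^r\alpha_ix_i+o(m^{e+\tau}),\\
m\,\Delta(\cG)&=m^{e+\tau}\sum_{i=1}^r\frac{\tau-i+1}{b}\,\alpha_{i-1}y_i+o(m^{e+\tau}).
\end{align*}
By semicontinuity, $\rank\cE_{mv}\geq h^0(\overline V,m(\Theta-vA))$. So \eqref{eq: volume} gives
\[
n_k\rank\cE_{mv}\geq\varepsilon\,\alpha_0x_0\,m^{e+\tau}-o(m^{e+\tau}).
\]
Set $\varepsilon'\coloneqq vr\tau/(bd')$, so that $\varepsilon'<\varepsilon\leq1$. Using \eqref{eq: xy}, the right-hand side of \eqref{eq: count} is at least
\[
m^{e+\tau}\Big(\varepsilon\,\alpha_0x_0+\sum_{i=1}^r\alpha_ix_i-\varepsilon'\sum_{i=1}^r\alpha_{i-1}x_{i-1}\Big)-o(m^{e+\tau}).
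\]
The bracket is at least $(\varepsilon-\varepsilon')\alpha_0x_0>0$, which concludes the proof.
\end{proof}

\subsection{Differentiation in the parameters.}

Let $W\subset\overline Y$ be a subvariety over $\mathbf k$. Let $\cW\subset B\times Y$ be the closure of its image, and let $V\subset Y$ be the image of $\cW$. We call $V$ the \emph{sweep} of $W$. One has $W\subset\overline V$, and $\cW\subset\cV$ dominates both $B$ and $V$.

\begin{lemma}\label{lemma: differentiation}
Let $W$ and $V$ be as above, and let $D$ be a line bundle on $Y$. For general $T$, and for every integer $k\geq0$,
\[
H^0(\cV_T,D+kF)\neq0\quad\Longrightarrow\quad H^0(W,D+\kappa k\Theta)\neq0.
\]
\end{lemma}

\begin{proof}
Let $B^\circ\subset B$ be a dense open set over which the direct image of $D_{|\cV}$ is free and commutes with base change. Let $(s_i)$ be a basis of this direct image, and let $\cW^\circ$ be the part of $\cW$ lying over $B^\circ$.

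Since $\dim\cW\geq\dim B$, the fibre $\cW^\circ_y\subset B$ over a general $y\in V$ has codimension at most $\nu\leq\tau$. It therefore meets a general $T$. The set of pairs $(T,y)$ with $T\cap\cW^\circ_y\neq\emptyset$ is thus constructible and dense. Hence, for general $T$, one has $T\cap\cW_y^\circ\neq\emptyset$ for all $y$ in a dense open subset of $V$. Fix such a $T$.

\smallskip\noindent\emph{Step 1: bounding a multiplicity.} Let $s$ be a non-zero section of $D+kF$ on the variety $\cV_T$. Choose $y\in V$ general, so that $s$ is not identically zero on the fibre $\P(K_{U,y})$, and so that there is a point $\sigma\in T\cap\cW^\circ_y$. On the projective space $\P(K_{U,y})$, the section $s$ is a non-zero form of degree $k$. It vanishes to order at most $k$ at $\sigma$.

By base change, $s=\sum f_is_i$ over $T\cap B^\circ$, where the $f_i$ are regular sections of $kF$. So some $s_i$ vanishes to order at most $k$ at $\sigma$ along $\P(K_{U,y})$. Its order $l$ at $\sigma$ along the larger space $\P(K_y)$ then also satisfies $l\leq k$.

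\smallskip\noindent\emph{Step 2: differentiating.} Let $w$ be a global section of $K\otimes\O_Y(\kappa\Theta)$. It defines a twisted vector field on the total space of $K_{|V}$, tangent to the fibres over $V$ and constant along them. The associated derivation $\partial_w$ is $\O_V$-linear. It therefore acts on sections of line bundles pulled back from $V$, whether or not $V$ is smooth. Over $B^\circ$, it maps sections of $D'+\O_B(j)$ on $\cV$ to sections of $D'+\kappa\Theta+\O_B(j-1)$, for every line bundle $D'$ on $V$.

By (C2), the values $w(y)$ span $K_y$. So there are sections $w_1,\dots,w_l$ such that $\partial_{w_1}\cdots\partial_{w_l}s_i$ does not vanish at $(\sigma,y)$. Multiply it by a section of $(k-l)\kappa\Theta$ which does not vanish at $y$. One obtains a section of $D+\kappa k\Theta+\O_B(-l)$ on $\cV_{|B^\circ}$ which is not identically zero on $\cW^\circ$. Its pull-back to $W$ is a non-zero section of $D+\kappa k\Theta$.
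\end{proof}

\subsection{Proof of Theorem \ref{thm: main}(i).}

We need two classical results. The first is the real Nakai criterion of Campana--Peternell \cite{CPe}, \cite[Theorem 2.3.18]{Laz}: a nef $\R$-class which is not ample has top self-intersection zero on some subvariety of positive dimension. The second is the algebraic Morse inequality \cite[Theorem 2.2.15 and Example 2.2.33]{Laz}: for nef classes $D,D'$ on a projective variety of dimension $e$,
\[
\operatorname{vol}(D-D')\geq D^e-e\,D^{e-1}\cdot D'.
\]
It holds for real classes by continuity of the volume.

\smallskip\noindent\emph{Choice of the constants.} Since $t>t_r(L)$ and $t_r(L)\leq a-1$, one can choose rational numbers $u_1,u_2$ with
\[
\max(0,a-t)<u_1<u_2<a-t_r(L).
\]
Then $\Theta-u_2A$ is $(A,r)$-nef. Let $\varepsilon$ be as in Lemma \ref{lemma: uniform}, and set $\delta\coloneqq\varepsilon/\nu$. Fix a rational number $b$ with $0<b<\delta/(2\kappa u_1)$. Take $d_0$ so large that, for $d\geq d_0$, Lemma \ref{lemma: uniform} applies and
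\begin{equation}\label{eq: b}
b>\frac{(u_1+1)\,r\,\tau}{\varepsilon\,d'}.
\end{equation}

Consider a system of degree at least $d_0$, and let
\[
u\coloneqq\sup\{u'\mid\Theta-u'A\text{ is nef on }\overline Y\}\in[1,+\infty].
\]
It is enough to show that $u>u_1$. Indeed, $\Theta-u_1A$ is then ample on $\overline Y$, hence on the general $Y_\sigma$. The same holds for $L+tA$, which differs from it by a positive multiple of $A$. Suppose from now on that $u\leq u_1$.

\smallskip\noindent\emph{A null subvariety.} The class $D_u\coloneqq\Theta-uA$ is nef and not ample on $\overline Y$. So there is a subvariety $W\subset\overline Y$ of positive dimension with
\begin{equation}\label{eq: null}
D_u^{\dim W}\cdot W=0.
\end{equation}
Let $V$ be the sweep of $W$, and let $e=\dim\overline V\geq1$.

\smallskip\noindent\emph{Sections on $\overline V$.} Choose a rational number $v\in[u+\delta/2,\,u+\delta]$. Lemma \ref{lemma: uniform} gives $D_u^e\cdot\overline V\geq2\varepsilon\deg\overline V$. The classes $D_u$, $A$, $\Theta-D_u$ and $\Theta-A$ are nef on $\overline V$, so $D_u^{e-1}\cdot A\cdot\overline V\leq\deg\overline V$. Hence
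\[
\big(D_u^e-e\,(v-u)\,D_u^{e-1}\cdot A\big)\cdot\overline V\geq(2\varepsilon-e\delta)\deg\overline V\geq\varepsilon\deg\overline V.
\]
Apply the Morse inequality to $\Theta-vA=D_u-(v-u)A$ on each component of $\overline V$. Since $\overline V$ is reduced, $h^0$ is additive over its components up to $O(m^{e-1})$. This proves \eqref{eq: volume}.

\smallskip\noindent\emph{A section on $W$.} Choose $T$ satisfying Lemma \ref{lemma: Siegel}, and also Lemma \ref{lemma: differentiation} for each of the countably many line bundles $D=m(\Theta-vA)$. This is possible because $\C$ is uncountable. As $v\leq u_1+1$, the inequality \eqref{eq: b} allows us to apply Lemma \ref{lemma: Siegel}. It gives a non-zero section of $m(\Theta-vA)+mbF$ on $\cV_T$, for some $m\geq1$. By Lemma \ref{lemma: differentiation},
\[
H^0\big(W,\;m\big((1+\kappa b)\Theta-vA\big)\big)\neq0.
\]
Thus $\Theta-u'A$ is $\Q$-effective on $W$, where $u'\coloneqq v/(1+\kappa b)$. The choice of $b$ gives $v\geq u+\delta/2>u(1+\kappa b)$, that is, $u'>u$. Therefore
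\[
D_u=\Big(1-\frac u{u'}\Big)\Theta+\frac u{u'}\,(\Theta-u'A)
\]
is big on $W$. A nef and big class has positive top self-intersection, and this contradicts \eqref{eq: null}. The theorem is proved. \qed

\subsection{The case of vector bundles and of cotangent bundles.}

From now on, $M$ is smooth of dimension $N\geq2$.

\begin{corollary}\label{cor: restriction}
Let $E$ be a vector bundle on $M$, and let $1\leq q\leq N$. The nef threshold of $E$ on a general complete intersection of codimension $q$ tends to $t_q(E)$ as the degrees go to infinity. Moreover, $t_q(E)<0$ if and only if $E$ is ample on some complete intersection of codimension $q$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm: main} on $Y=\P(E^\vee)$ to a sum of $q$ systems as in Example \ref{ex: systems}(a). This gives the first claim, and the direct implication in the second one.

Conversely, suppose that $E$ is ample on a complete intersection of degrees $d_1,\dots,d_q$. Then $E\tw{t}$ is ample on it for some rational $t<0$, and hence on the general complete intersection $Z$ of these degrees. For any subvariety $V$, the cycle $d_1\cdots d_q\,A^q\cdot V$ is represented by $V\cap\pi^{-1}(Z)$ for general $Z$. So $\xi+tA$ is $(A,q)$-nef.
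\end{proof}

The next statement is Theorem \ref{thm: A} when $q=0$.

\begin{theorem}\label{thm: cotangent}
Let $1\leq c<N$ and $0\leq q\leq N-c$, and let $t\neq t_{2c+q}(\Omega_M)$. Consider hypersurfaces $H_1,\dots,H_{c+q}$ of $M$ of sufficiently large degrees, and set
\[
X=H_1\cap\dots\cap H_c,\qquad Z=H_1\cap\dots\cap H_{c+q}.
\]
\begin{enumerate}[(i)]
\item If $t>t_{2c+q}(\Omega_M)$ and the $H_j$ are general, then $\Omega_X\tw{t}$ is ample on $Z$.
\item If $t<t_{2c+q}(\Omega_M)$ and $X$ is smooth of codimension $c$, then $\Omega_X\tw{t}$ is not nef on $Z$.
\end{enumerate}
\end{theorem}

\begin{proof}
On $Y=\P(TM)$, take the sum of $c$ systems as in Example \ref{ex: systems}(b) and $q$ systems as in Example \ref{ex: systems}(a). This is a system of $2c+q$ conditions. When $X$ is smooth of codimension $c$, its zero scheme is $\P(TX_{|Z})$, and $\xi$ restricts to the tautological class. Apply Theorem \ref{thm: main}.
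\end{proof}

\section{Applications.}\label{sect: applications}

\subsection{First application: ample cotangent bundles in codimension $n-1$.}\label{subs: general type}

The slope of a torsion-free sheaf $Q$ is $c_1(Q)\cdot A^{N-1}/\rank Q$. We denote by $\mu_{\min}(E)$ the smallest slope of a non-zero torsion-free quotient of $E$.

\begin{lemma}\label{lemma: slope}
For every vector bundle $E$ on $M$, one has $t_{N-1}(E)=-\mu_{\min}(E)/A^N$.
\end{lemma}

\begin{proof}
Let $C$ be a general complete intersection curve of multi-degree $(k,\dots,k)$, with $k\gg0$. By the restriction theorems of Mehta--Ramanathan and Flenner \cite[Theorems 7.1.1 and 7.2.1]{HL}, the Harder--Narasimhan filtration of $E$ restricts to that of $E_{|C}$. On a smooth curve, $E\tw{t}$ is nef if and only if $\mu_{\min}(E_{|C})+t\,A\cdot C\geq0$ \cite[Theorem 6.4.15]{Laz}. So the nef threshold of $E_{|C}$ equals $-\mu_{\min}(E)/A^N$. One concludes with Corollary \ref{cor: restriction}.
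\end{proof}

The following consequence of known results supplies many examples.

\begin{lemma}\label{lemma: general type}
If $M$ is of general type, then $\mu_{\min}(\Omega_M)>0$.
\end{lemma}

\begin{proof}
Let $Q$ be a non-zero torsion-free quotient of $\Omega_M$ with $c_1(Q)\cdot A^{N-1}\leq0$. Since $K_M$ is pseudoeffective, so is $c_1(Q)$, by Campana--P\u aun \cite[Theorem 1.2]{CPa}. Hence $c_1(Q)$ is numerically trivial. The kernel of $\Omega_M\to Q$ has rank $p<N$, and its determinant is numerically equivalent to $K_M$. This determinant is therefore a big invertible subsheaf of $\Omega^p_M$. But such a subsheaf has Iitaka dimension at most $p$, by Bogomolov's theorem \cite{Bog}.
\end{proof}

\begin{theorem}\label{thm: odd}
Suppose that $N=2n-1$, with $n\geq2$. Consider complete intersections $X\subset M$ of $n-1$ hypersurfaces of sufficiently large degrees.
\begin{enumerate}[(i)]
\item If $\mu_{\min}(\Omega_M)>0$, for instance if $M$ is of general type, then $\Omega_X$ is ample for general $X$.
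\item If $\mu_{\min}(\Omega_M)<0$, or if $\mu_{\min}(\Omega_M)=0$ and $n=2$, then $\Omega_X$ is not ample for any smooth $X$.
\end{enumerate}
\end{theorem}

\begin{proof}
Here $2c=N-1$. When $\mu_{\min}(\Omega_M)\neq0$, the statement is Theorem \ref{thm: A} for $t=0$, combined with Lemmas \ref{lemma: slope} and \ref{lemma: general type}.

Suppose that $N=3$ and $\mu_{\min}(\Omega_M)=0$. Let $Q$ be a semistable torsion-free quotient of $\Omega_M$ of slope $0$, and let $\rho$ be its rank. Let $V\subset\P(TM)$ be the closure of $\P(Q^\vee)$, taken over the open set where $Q$ is locally free. It has dimension $\rho+2$ and dominates $M$. For a general $X$ of large degree $d$, the scheme $V\cap\P(TX)$ has class $dA\cdot(dA+\xi)\cdot V$. This class has positive $\Theta$-degree, so the scheme is non-empty, of dimension $\rho$. Since $\xi^\rho\cdot A^2\cdot V=c_1(Q)\cdot A^2=0$, one finds
\[
\xi^\rho\cdot\big(V\cap\P(TX)\big)=d\;\xi^{\rho+1}\cdot A\cdot V.
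\]
By openness of ampleness, it is enough to show that this number is at most $0$.

Let $\Sigma\in|kA|$ be a general surface, with $k$ so large that $Q_{|\Sigma}$ is semistable. Choose a birational morphism $g\colon\Sigma'\to\Sigma$ from a smooth surface such that $Q'\coloneqq g^*Q/\text{torsion}$ is locally free. Then $\P(Q'^\vee)$ maps birationally onto $V\cap\pi^{-1}(\Sigma)$, so that
\[
k\;\xi^{\rho+1}\cdot A\cdot V=c_1(Q')^2-c_2(Q').
\]
The bundle $Q'$ is semistable of degree $0$ with respect to the nef and big class $g^*A$. The Hodge index theorem gives $c_1(Q')^2\leq0$. Bogomolov's inequality, in the form \cite[Theorem 7.3.3]{HL}, gives $2\rho\,c_2(Q')\geq(\rho-1)c_1(Q')^2$. Therefore
\[
c_1(Q')^2-c_2(Q')\leq\frac{\rho+1}{2\rho}\,c_1(Q')^2\leq0.\qedhere
\]
\end{proof}

\subsection{Second application: the degrees in Debarre's conjecture.}\label{subs: degrees}

Let $X\subset\P^N$ be a smooth complete intersection of dimension $n$ and multi-degree $(d_1,\dots,d_c)$. The number $\xi^{2n-1}$ on $\P(TX)$ equals $\deg X$ times the coefficient of $h^n$ in
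\begin{equation}\label{eq: Segre}
\frac{(1+d_1h)\cdots(1+d_ch)}{(1+h)^{N+1}}.
\end{equation}
It is positive when $\Omega_X$ is ample. For surfaces, it equals $c_1^2-c_2$.

\begin{corollary}\label{cor: first degree}
Let $n\geq2$, and let $M\subset\P^{2n}$ be any smooth hypersurface, of degree $d_1$. The intersection of $M$ with $n-1$ general hypersurfaces of sufficiently large degrees has ample cotangent bundle if and only if $d_1\geq2n+2$.
\end{corollary}

\begin{proof}
If $d_1\geq2n+2$, then $K_M$ is ample and Theorem \ref{thm: odd} applies. For the converse, write $(1+d_1h)/(1+h)^{2n+1}=\sum\gamma_ih^i$. The coefficient of $h^n$ in \eqref{eq: Segre} is
\[
\sum_{i=1}^n\gamma_i\,\mathrm{e}_{n-i}(d_2,\dots,d_n),
\]
where $\mathrm e_k$ is the $k$th elementary symmetric function. For large $d_2,\dots,d_n$, its sign is that of the first non-zero term of $\gamma_1,\gamma_2,\dots$. Now $\gamma_1=d_1-2n-1$, and $\gamma_2=-n(2n+1)$ when $d_1=2n+1$. So the coefficient is negative whenever $d_1\leq2n+1$.
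\end{proof}

\begin{corollary}\label{cor: surfaces}
Fix $N\geq4$. For all but finitely many multi-degrees $d_1\leq\dots\leq d_{N-2}$, the following conditions on a general complete intersection surface $X\subset\P^N$ are equivalent:
\begin{enumerate}[(a)]
\item $\Omega_X$ is ample;
\item $c_1^2(X)>c_2(X)$;
\item $d_1+\dots+d_{N-3}\geq N+2$.
\end{enumerate}
\end{corollary}

\begin{proof}
Condition (a) always implies (b). Suppose that there are infinitely many exceptions. One can then find a sequence of exceptions in which $d_1,\dots,d_k$ are constant and the other degrees tend to infinity, for some $0\leq k\leq N-3$. Fix a smooth complete intersection $M$ of multi-degree $(d_1,\dots,d_k)$. By openness, (a) holds as soon as one surface of the given multi-degree inside $M$ has ample cotangent bundle.

If $k\leq N-4$, then $X$ has codimension $c\geq2$ in $M$, and $2c\geq\dim M$. By Theorem \ref{thm: A}, all three conditions hold far along the sequence.

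If $k=N-3$, then $M$ is a threefold with $K_M=\O(d_1+\dots+d_k-N-1)$. If (c) holds, then so does (a) far along the sequence, by Theorem \ref{thm: odd}. Suppose that (c) fails. With $d=d_{N-2}$ and $A=\O(1)$, one has
\[
c_1^2(X)-c_2(X)=d^2\,K_M\cdot A^2+d\,\big(c_1^2(M)-c_2(M)\big)\cdot A.
\]
If $K_M\cdot A^2<0$, this is negative for large $d$. If $K_M=0$, it is negative because $c_2(M)=\frac12(d_1^2+\dots+d_k^2-N-1)A^2$ has positive degree. So all three conditions fail far along the sequence. In every case, we reach a contradiction.
\end{proof}

\subsection{Third application: intermediate ampleness.}\label{subs: intermediate}

As in \cite[Section 4.3]{Ete}, a vector bundle $E$ on $(X,A)$ is called \emph{$q$-ample} if there is $\lambda>0$ such that $H^i(X,S^mE(-l))=0$ for all $i>q$, $l\geq1$ and $m\geq\lambda l$. See \cite{Tot} for this notion. The next lemma is a variant of K\"uronya's vanishing theorem \cite{Kur}, and it is proved in the same way.

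\begin{lemma}\label{lemma: Kuronya}
Let $E$ be a vector bundle on a projective scheme $X$, polarized by $A$. Let $Z\subset X$ be cut out by a regular sequence of $q\geq0$ sections of multiples of $A$. Suppose that $E\tw{t}$ is ample on $Z$, for some $t\in\Q$. Then there is $m_0$ such that
\[
H^i(X,S^mE(l))=0\qquad\text{for all }i>q,\ m\geq m_0,\ l\geq tm.
\]
In particular, if $E$ is ample on $Z$, then $E$ is $q$-ample.
\end{lemma}

\begin{proof}
For $q=0$, choose $m_0$ large and divisible. Then $m\xi+lA$ is the sum of $m_0(\xi+tA)$ and a nef line bundle, and Fujita's vanishing theorem \cite[Theorem 1.4.35]{Laz} applies.

For $q>0$, let $H\in|kA|$ be the divisor of the first section. By induction, $H^{i-1}(H,S^mE(l+k))=0$ in the stated range. So $H^i(X,S^mE(l))$ embeds in $H^i(X,S^mE(l+k))$. Iterating, it embeds in a group which is zero by Serre vanishing.

For the last assertion, take $t<0$ and $\lambda=\max(m_0,1/|t|)$.
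\end{proof}

\begin{theorem}\label{thm: intermediate}
Let $M$ be a smooth projective variety of dimension $N$.
\begin{enumerate}[(i)]
\item Let $1\leq c\leq N/2$ and $t\in\Q$. For a general complete intersection $X\subset M$ of codimension $c$ and of sufficiently large degrees, one has $H^i(X,S^m\Omega_X(l))=0$ for $i>N-2c$, $m\gg0$ and $l\geq tm$. In particular, $\Omega_X$ is $(N-2c)$-ample for large degrees.
\item Suppose that $\Omega_M$ is ample on some complete intersection of codimension $q\geq2$. Then, for a general hypersurface $H$ of large degree, $\Omega_H$ is ample on a complete intersection of codimension $q-2$ in $H$. In particular, $\Omega_H$ is $(q-2)$-ample.
\end{enumerate}
\end{theorem}

\begin{proof}
For (i), apply Theorem \ref{thm: cotangent} with $q=N-2c$, noting that $t_N(\Omega_M)=-\infty$. For (ii), Corollary \ref{cor: restriction} gives $t_q(\Omega_M)<0$, and one applies Theorem \ref{thm: cotangent} with $c=1$ and with $q-2$ in place of $q$. In both cases, Lemma \ref{lemma: Kuronya} concludes.
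\end{proof}

\begin{remark}
Etesse asked whether $\Omega_H$ is $(q-2)$-ample under the weaker hypothesis that $\Omega_M$ is $q$-ample. This is false. Let $M\subset\P^4$ be a smooth quartic. By \cite{HLS}, one has $H^0(M,S^mTM(l))=0$ for $m\geq1$ and $l\leq m$. By Serre duality, $\Omega_M$ is $2$-ample. But by \eqref{eq: Segre}, a smooth surface $H\in|\O_M(d)|$ satisfies $c_1^2-c_2=-4d(d+5)<0$. So $\Omega_H$ is never ample.
\end{remark}

\subsection{Fourth application: complete intersections of small codimension in $\P^N$.}\label{subs: projective}

Let $M=\P^N$ and $A=\O(1)$. Then $Y=\P(T\P^N)$ is the flag variety of pairs $(x,\ell)$, where $\ell$ is a line through the point $x$. Set $h\coloneqq A$ and $g\coloneqq\xi+A$, so that
\[
\xi+tA=g+zh,\qquad z\coloneqq t-1.
\]

\begin{proposition}\label{prop: PN}
For $0\leq r<N$, one has $t_r(\Omega_{\P^N})=2-\frac rN$. Moreover,
\begin{equation}\label{eq: phi}
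\varphi_r(z)\coloneqq(g+zh)^{2N-1-r}\cdot h^r=\binom{2N-1-r}{N-1}\,z^{N-1-r}\Big(z-1+\frac rN\Big).
\end{equation}
\end{proposition}

\begin{proof}
The class of a subvariety of $Y$ is a non-negative combination of Schubert classes, by Kleiman's transversality theorem. It is thus enough to test Schubert varieties.

Fix a flag $\P^0\subset\dots\subset\P^N$, and let $Y_i\coloneqq\P(T\P^i)\subset Y$. The class $g$ is the tautological class of $Y_i=\P(T\P^i(-1))$, and the total Segre class of $T\P^i(-1)$ is $1-h$. So on $Y_i$ one has $h^ig^{i-1}=1$ and $h^{i-1}g^i=-1$, and the other monomials of top degree vanish. In other words, for a form $f(h,g)$ of degree $2i-1$,
\[
\int_{Y_i}f=[h^ig^i]\;(g-h)f,
\]
where brackets denote the extraction of a coefficient.

The Schubert varieties $V_{ij}$ are indexed by pairs $i\neq j$ in $\{0,\dots,N\}$. Let $p=\dim V_{ij}\geq r$, and put $f=h^r(g+zh)^{p-r}$. Assume that $z\geq1-\frac rN$.

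\smallskip\noindent\emph{Case $i<j$.} Here $V_{ij}=\{x\in\P^i,\ \ell\subset\P^j\}$ has dimension $p=i+j-1$, and class $h^{j-i}$ in $Y_j$. Thus
\[
\int_{V_{ij}}f=[h^ig^{j-1}]f-[h^{i-1}g^j]f.
\]
If $i\leq r$, the second coefficient vanishes and the first is non-negative. If $i>r$, the difference equals
\[
\binom{p-r}{j-1}z^{i-r-1}\Big(z-\frac{i-r}j\Big).
\]
This is non-negative, since $\frac{i-r}j\leq1-\frac rN$.

\smallskip\noindent\emph{Case $i>j$.} Here $V_{ij}=\{\ell\subset\P^i,\ \ell\cap\P^j\neq\emptyset\}$ has dimension $p=i+j$. It is the preimage of a special Schubert variety in the Grassmannian of lines of $\P^i$. The dual of the universal rank $2$ bundle has Chern roots $h$ and $g$, so the class of $V_{ij}$ in $Y_i$ is $(g^{i-j}-h^{i-j})/(g-h)$. Thus
\[
\int_{V_{ij}}f=[h^ig^j]f-[h^jg^i]f.
\]
If $j<r$, the second coefficient vanishes and the first is non-negative. If $j\geq r$, the difference equals
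\[
\binom{p-r}{j}z^{j-r}\Big(z^{i-j}-\prod_{l=j+1}^i\Big(1-\frac rl\Big)\Big).
\]
This is non-negative, since each factor of the product is at most $1-\frac rN$.

\smallskip
This shows that $t_r\leq2-\frac rN$. For $(i,j)=(N,N-1)$ one has $V_{ij}=Y$, and the last formula, which is an identity of polynomials in $z$, becomes \eqref{eq: phi}. It is negative for $0<z<1-\frac rN$, whence the opposite inequality.
\end{proof}

In the rest of this section, $1\leq c<\frac N2$ and $t_*\coloneqq2-\frac{2c}N$. We also put $e\coloneqq2N-1-2c$. If $X$ is a smooth complete intersection of multi-degree $(d_1,\dots,d_c)$, then $\P(TX)$ has dimension $e$. With $d=\min d_j$, its class in $Y$ is
\begin{equation}\label{eq: PTX}
\prod_{j=1}^cd_jh\,(d_jh+\xi)=(d_1\cdots d_c)^2\,\big(h^{2c}+O(1/d)\big).
\end{equation}

\begin{theorem}\label{thm: slopes}
Let $t\neq t_*$, and let $X\subset\P^N$ be a general complete intersection of codimension $c$ and of sufficiently large degrees. If $t>t_*$, then $\Omega_X\tw{t}$ is ample. If $t<t_*$, then $\Omega_X\tw{t}$ is not pseudoeffective; in particular
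\[
H^0(X,S^m\Omega_X(l))=0\qquad\text{for all }m\geq1\text{ and }l\leq tm.
\]
\end{theorem}

\begin{proof}
The first claim follows from Theorem \ref{thm: A} and Proposition \ref{prop: PN}. Let $t<t_*$, and consider the function
\[
\psi(t')\coloneqq(\xi+t'h)^{e-1}\cdot(\xi+th)\cdot h^{2c}.
\]
By \eqref{eq: phi}, the polynomial $\varphi_{2c}$ vanishes at $t_*-1$, with positive derivative. Therefore
\[
\psi(t_*)=\frac{t-t_*}{e}\,\varphi_{2c}'(t_*-1)<0.
\]
Fix $t'>t_*$ with $\psi(t')<0$. For general $X$ of large degrees, $\xi+t'h$ is ample on $\P(TX)$. By \eqref{eq: PTX}, one also has $(\xi+t'h)^{e-1}\cdot(\xi+th)\cdot\P(TX)<0$. So $\xi+th$ is not pseudoeffective on $\P(TX)$.
\end{proof}

\begin{theorem}\label{thm: natural}
Let $I\subset\R\setminus\{1,t_*\}$ be a compact interval, and set
\[
i(I)\coloneqq\begin{cases}0&\text{if }I\subset(t_*,+\infty),\\1&\text{if }I\subset(1,t_*),\\N-2c&\text{if }I\subset(-\infty,1).\end{cases}
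\]
Let $X\subset\P^N$ be a general complete intersection of codimension $c$ and of sufficiently large degrees. For $m\gg0$ and $l/m\in I$, the group $H^i(X,S^m\Omega_X(l))$ is non-zero if and only if $i=i(I)$. Its dimension is therefore given by the Riemann--Roch formula.
\end{theorem}

\begin{proof}
Enlarging $I$ slightly, one may assume that its endpoints are rational. If $I\subset(t_*,+\infty)$, the higher cohomology vanishes by Theorem \ref{thm: slopes} and Lemma \ref{lemma: Kuronya} with $q=0$.

For the other two cases, use the Koszul resolution of $\O_{\P(TX)}$ on $Y$, as in \cite[Section 2.4]{Ete}. It has length $2c$, and its terms are iterated extensions of finitely many fixed line bundles. Twist it by $m\xi+lh$. The line bundles which occur are then of the form $m'\xi+l'h$, with $m'-m$ and $l'-l$ bounded. By Bott's theorem (see \cite[Section 1.3]{Ete}), for $m'\geq0$, such a line bundle has cohomology only in degree $1$ if $m'\leq l'<2m'$, and only in degree $N$ if $l'<m'-1$.

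If $I\subset(1,t_*)$, the first condition holds for $m\gg0$. Hence $H^i(X,S^m\Omega_X(l))=0$ for $i\geq2$. The group $H^0$ vanishes by Theorem \ref{thm: slopes}.

If $I\subset(-\infty,1)$, the second condition holds for $m\gg0$. Hence $H^i(X,S^m\Omega_X(l))=0$ for $i<N-2c$, as is known from \cite{BR,Sch}. The groups with $i>N-2c$ vanish by Theorem \ref{thm: intermediate}(i).

It remains to see that the Euler characteristic is non-zero. Uniformly for $l/m\in I$, one has
\[
\chi(X,S^m\Omega_X(l))=\frac{m^e}{e!}\,\Big(\xi+\frac lm\,h\Big)^e\cdot\P(TX)+O(m^{e-1}).
\]
By \eqref{eq: phi}, the function $t\mapsto\varphi_{2c}(t-1)$ has no zero on $I$. By \eqref{eq: PTX}, for large degrees, the intersection number above is thus bounded away from zero on $I$. This concludes the proof.
\end{proof}

\end{document}
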